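\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\Ha}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\osc}{osc}

\title[Quantitative partial regularity of harmonic maps]{Quantitative partial regularity of harmonic maps from Alexandrov and RCD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a weakly harmonic map from an $\RCD(K,n)$ space to a compact manifold is Lipschitz wherever its scale-invariant energy is small at all scales. For energy minimizing maps from a noncollapsed space to a simply connected target, we bound the gradient in $L^q$ for every $q<3$ and show that the singular set has Minkowski dimension at most $n-3$. In dimension three we reach the endpoint: the gradient is in weak $L^3$, and the number of singular points is uniformly bounded.
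\end{abstract}

\maketitle

\section{Introduction}

Schoen--Uhlenbeck \cite{SU} showed that an energy minimizing map between smooth manifolds is smooth outside a closed set of codimension three. Cheeger--Naber \cite{CN} obtained $L^q$ bounds on the gradient for all $q<3$, and Naber--Valtorta \cite{NV} obtained the endpoint, a bound in weak $L^3$. These results rest on the monotonicity formula, which is not available when the curvature of the domain is only bounded from below. For Alexandrov spaces, Lin \cite{Lin} proved partial H\"older regularity and conjectured partial Lipschitz regularity. His conjecture was settled as follows.

\begin{thm}[Ge--Jiang--Zhang \cite{GJZ}]\label{old}
A continuous weakly harmonic map from a domain in an $n$-dimensional Alexandrov space to a compact smooth manifold is locally Lipschitz. Hence, by \cite{Lin}, an energy minimizing map is locally Lipschitz outside a closed set of Hausdorff dimension at most $n-3$.
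\end{thm}

Alexandrov spaces belong to the larger class of $\RCD(K,n)$ spaces, which have Ricci curvature at least $K$ and dimension at most $n$ in a synthetic sense \cite{Pe,ZZ10}. Lipschitz regularity for $\mathrm{CAT}(0)$ targets was proved by Zhang--Zhu \cite{ZZ18} on Alexandrov spaces, and by Mondino--Semola \cite{MS} and Gigli \cite{Gi3} on RCD spaces. Building on \cite{GGZZ}, Gennaioli \cite{Gen} treated minimizers from RCD spaces into a ball of radius less than $\pi/2$ in a $\mathrm{CAT}(1)$ space. In these works the hypotheses on the target exclude singularities. For bounded measurable metrics on a Euclidean ball, where singularities do occur, see Shi \cite{Shi}, Ishizuka--Wang \cite{IW} and Cheng \cite{Ch}. The last paper gives the dimension bound $n-2-\epsilon$ for simply connected targets.

Throughout, $(X,d,\m)$ is an $\RCD(K,n)$ space with $K\le0$ and $2\le n<\infty$, rescaled so that $\diam X\ge2$. The target $N\subset\R^\ell$ is a closed connected $C^\infty$ manifold. For a map $u$ from an open set $\Omega\subset X$ to $N$, put
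\[
\theta(x,r):=r^2\fint_{B_r(x)}|\nabla u|^2\,{\rm d}\m .
\]
Our first result extends Theorem \ref{old} to all RCD spaces and replaces continuity by a condition on the energy.

\begin{thm}\label{A}
There are $\epsilon,C>0$, depending only on $K,n,N$, with the following property. Let $u:\Omega\to N$ be weakly harmonic, and let $B_r(p)\subset\Omega$ with $r\le1$.
\begin{enumerate}
\item If $\theta(y,s)\le\epsilon^2$ whenever $d(p,y)+s\le r$, then $u$ is Lipschitz on $B_{r/2}(p)$ with constant at most $C\theta(p,r)^{1/2}/r$.
\item If $\osc_{B_r(p)}u\le\epsilon$, then $u$ is Lipschitz on $B_{r/2}(p)$ with constant at most $Cr^{-1}\osc_{B_r(p)}u$.
\item If $|\nabla u|\in L^n_{\rm loc}(\Omega)$, then $u$ is locally Lipschitz. When $n=2$, this applies to every weakly harmonic map.
\end{enumerate}
\end{thm}

Part (1) is the counterpart of the theorems of Evans \cite{Ev}, Bethuel \cite{Be} and Rivi\`ere--Struwe \cite{RS}. Part (2) contains the main theorem of \cite{GJZ}, with constants that no longer depend on the energy, the volume or $\Omega$.

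To measure the singular set we use the regularity scale
\[
r_u(x):=\sup\{r\in(0,1]:\ B_r(x)\subset\Omega,\ |\nabla u|\le1/r\text{ a.e. on }B_r(x)\},
\]
with $\sup\emptyset=0$. It is a $1$-Lipschitz function, and $u$ is locally Lipschitz outside the closed set $\mathrm{Sing}(u):=\{r_u=0\}$. The space $X$ is \emph{noncollapsed} if $n$ is an integer and $\m=\Ha^n$. Every $n$-dimensional Alexandrov space is noncollapsed.

\begin{thm}\label{B}
Let $N$ be simply connected and let $u:B_2(p)\to N$ be energy minimizing.
\begin{enumerate}
\item There are $q>2$ and $C$, depending only on $K,n,N$, such that
\[
\m\big(\{r_u<s\}\cap B_1(p)\big)\le Cs^q\,\m(B_1(p))\qquad(0<s\le1).
\]
\item Suppose that $X$ is noncollapsed, $n\ge3$ and $\Ha^n(B_1(p))\ge v_0>0$. For every $q\in[1,3)$ there is $C=C(K,n,N,v_0,q)$ such that
\[
\Ha^n\big(\{r_u<s\}\cap B_1(p)\big)\le Cs^q\quad(0<s\le1),\qquad \int_{B_1(p)}|\nabla u|^q\,{\rm d}\Ha^n\le C .
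\]
In particular, $\mathrm{Sing}(u)\cap B_1(p)$ has Minkowski dimension at most $n-3$.
\end{enumerate}
\end{thm}

\begin{thm}\label{C}
In Theorem \ref{B}(2), let $n=3$. There is $C=C(K,N,v_0)$ such that, for every $s\in(0,1]$, the set $\{r_u<s\}\cap B_1(p)$ is covered by at most $C$ balls of radius $s$. Consequently,
\[
\#\big(\mathrm{Sing}(u)\cap B_1(p)\big)\le C,\qquad \sup_{t>0}\,t^3\,\Ha^3\big(\{|\nabla u|>t\}\cap B_1(p)\big)\le C .
\]
\end{thm}

To our knowledge, Theorems \ref{B}(2) and \ref{C} are new for Alexandrov spaces. The uniformity of their constants appears to be new even for smooth manifolds with lower bounds on Ricci curvature and volume. For maps from $\R^3$ to $S^2$, the bound on the number of singular points is due to Almgren--Lieb \cite{AL}.

\begin{rem}
The minimizer $(x,y)\mapsto x/|x|$ from $\R^3\times\R^{n-3}$ to $S^2$ (see \cite{BCL}) shows that the range $q<3$ and Theorem \ref{C} are optimal. The minimizers $x\mapsto e^{ikx_1}\in S^1$ show that estimates independent of the energy require some hypothesis on $\pi_1(N)$. Two questions are not settled here: the weak $L^3$ bound for $n\ge4$, and energy-dependent versions of Theorems \ref{B} and \ref{C} for targets that are not simply connected.
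\end{rem}

The proof of Theorem \ref{A} follows the strategy of Rivi\`ere--Struwe, with Schikorra's variational construction of the gauge \cite{Sc}. In place of the $L^p$ theory of the Hodge decomposition we use two truncation lemmas. For Theorem \ref{B}, the projection method of Hardt--Kinderlehrer--Lin \cite{HKL} gives compactness of minimizers on varying spaces. Monotonicity holds on cones, so it holds up to a small error at most scales. These errors need not be summable, but the covering scheme of \cite{CN} tolerates them. Related arguments for other problems on RCD spaces appear in \cite{ABS,FMS}. The endpoint requires control of the accumulated error. In dimension three we obtain it from conformal invariance and Sard's theorem, which give a dense set of energy levels that cannot be crossed upwards at an almost conical scale.

Sect.~2 collects background material, and Sect.~3 contains the truncation lemmas. Theorem \ref{A} is proved in Sect.~4, Theorem \ref{B} in Sects.~5 and 6, and Theorem \ref{C} in Sect.~7.

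\section{Preliminaries}

Unless stated otherwise, constants depend only on $K,n,N$. Integrals are taken with respect to $\m$, and $f_B$ is the mean of $f$ on $B$. A ball $B$ of radius at most $1/2$ is \emph{normalized} by rescaling $d$ and $\m$ so that its radius and measure are $1$. This preserves the $\RCD(K,n)$ condition.

\subsection{Sobolev spaces and harmonic functions}

We use the first order calculus of \cite{Gi1}. The space $W^{1,2}(U)$ consists of the $f\in W^{1,2}_{\rm loc}(U)$ with $f,|\nabla f|\in L^2(U)$, and $W^{1,2}_0(U)$ is the closure of the Lipschitz functions with compact support in $U$. An $L^2$ vector field $V$ on $X$ is \emph{divergence free} if $\int\ip V{\nabla\phi}=0$ for all $\phi\in W^{1,2}(X)$.

The space $X$ is proper and geodesic, and satisfies the Bishop--Gromov inequality. Thus $\m$ is locally doubling and vanishes on spheres. By \cite{Ra,HK} there is $q_0<2$ such that, on balls $B$ of radius $r\le100$,
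\begin{equation}\label{poin}
\fint_B|f-f_B|\le Cr\fint_B|\nabla f|,\qquad
\Big(\fint_B|f-f_B|^2\Big)^{\frac12}\le Cr\Big(\fint_B|\nabla f|^{q_0}\Big)^{\frac1{q_0}} .
\end{equation}
There is also $\kappa>1$ such that, on a normalized ball,
\begin{equation}\label{sob}
\|f\|_{2\kappa}\le C\|\nabla f\|_2\qquad(f\in W^{1,2}_0(B)).
\end{equation}
Maximal function estimates, Whitney coverings, and the lemmas of John--Nirenberg and Gehring are available in this setting; see \cite{BB}.

The \emph{harmonic replacement} of $f\in W^{1,2}(B)$ is the minimizer $h$ of the energy in $f+W^{1,2}_0(B)$. It takes values between the essential infimum and supremum of $f$. By Jiang's gradient estimate \cite{Ji} and \eqref{poin}, a harmonic function on a ball $B$ of radius at most $1$ satisfies
\begin{equation}\label{grad}
\sup_{\frac12B}|\nabla h|\le C\fint_B|\nabla h| .
\end{equation}
Suprema and oscillations are understood in the essential sense.

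\subsection{Convergence and cones}\label{conv}

Let $X_i\to X$ be a pointed measured Gromov--Hausdorff convergent sequence of $\RCD(K,n)$ spaces. We use two facts from \cite{AH1,AH2}.
\begin{enumerate}
\item[(a)] Uniformly bounded functions $f_i$ with locally bounded energy subconverge strongly in $L^2_{\rm loc}$ to some $f\in W^{1,2}_{\rm loc}$. Every weak limit of the measures $|\nabla f_i|^2\m_i$ dominates $|\nabla f|^2\m$.
\item[(b)] Every $f\in W^{1,2}(X)$ is the strong $L^2$ limit of functions $f_i$ with $|\nabla f_i|^2\to|\nabla f|^2$ strongly in $L^1$. In particular, the $|\nabla f_i|^2$ are equi-integrable, and $|\nabla f_i|^2\m_i\rightharpoonup|\nabla f|^2\m$.
\end{enumerate}

Now let $X$ be noncollapsed and $n\ge3$. Let $\mathsf V(y,r)$ be the ratio of $\Ha^n(B_r(y))$ to the volume of an $r$-ball in the $n$-dimensional model space of Ricci curvature $K$. It is nonincreasing in $r$ and at most $1$. Noncollapsed spaces with a lower bound on the volume of the central unit ball form a compact class, and $\Ha^n$ converges along convergent sequences \cite{DG2}.

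If $K=0$ and $\mathsf V(y,\cdot)$ is constant, then $X$ is the metric measure cone, with vertex $y$, over a noncollapsed $\RCD(n-2,n-1)$ space $Z$ \cite{DG1,Ke,DG2}. On such a cone, Sobolev functions are absolutely continuous along almost every ray, and
\begin{equation}\label{warp}
|\nabla f|^2=|\partial_rf|^2+r^{-2}|\nabla_Zf|^2 ;
\end{equation}
see \cite{GH}. We will also use Gigli's splitting theorem \cite{Gi2}: an $\RCD(0,n)$ space containing a line splits off that line isometrically.

Finally, for $f\in W^{1,2}_{\rm loc}$ on a noncollapsed space,
\begin{equation}\label{thin}
\Ha^{n-2}\Big(\Big\{y:\ \limsup_{r\to0}r^{2-n}\int_{B_r(y)}|\nabla f|^2>0\Big\}\Big)=0 .
\end{equation}
Indeed, this set is $\m$-null by Lebesgue's differentiation theorem, and \eqref{thin} then follows from Vitali's covering lemma.

\subsection{Harmonic maps}

Let $\pi$ be the nearest point projection onto $N$, and let $\Pi(y)$ be the orthogonal projection onto $T_yN$.

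\begin{defn}
A map $u\in W^{1,2}_{\rm loc}(\Omega,N)$ is \emph{weakly harmonic} if
$\int\ip{\nabla u}{\nabla(\Pi(u)\psi)}=0$
for all bounded $\psi\in W^{1,2}(\Omega,\R^\ell)$ with compact support. It is \emph{energy minimizing} if $\int_F|\nabla u|^2\le\int_F|\nabla v|^2$ whenever $v\in W^{1,2}_{\rm loc}(\Omega,N)$ agrees with $u$ outside a compact set $F\subset\Omega$.
\end{defn}

The variations $\pi(u+t\psi)$ show that minimizers are weakly harmonic. Write $\Pi=\Pi(u)$ and $\A:=\Pi\nabla\Pi-(\nabla\Pi)\Pi$. This is an antisymmetric matrix of vector fields, and $|\A|\le C|\nabla u|$. Since $\Pi\nabla u=\nabla u$ and $\Pi(\nabla\Pi)\Pi=0$, a weakly harmonic map satisfies
\begin{equation}\label{eq}
\int\ip{\nabla u}{\nabla\psi}=\sum_{i,j}\int\psi^i\ip{\A_{ij}}{\nabla u^j}.
\end{equation}
By approximation, \eqref{eq} holds for all bounded $\psi\in W^{1,2}_0(B,\R^\ell)$, whenever $B\subset\Omega$ is a ball on which $u$ has finite energy.

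\section{Estimates for Poisson equations and div-curl products}

In this section $B=B_1(x)$ is a normalized ball. The first lemma uses the truncation method of Boccardo--Gallou\"et \cite{BG}.

\begin{lem}\label{trunc}
Suppose that $w\in W^{1,2}_0(B)$ satisfies
\[
\Big|\int\ip{\nabla w}{\nabla\phi}\Big|\le\eta\big(\|\nabla\phi\|_2+\|\phi\|_\infty\big)
\]
for all bounded $\phi\in W^{1,2}_0(B)$. Then $\|w\|_1+\|\nabla w\|_1\le C\eta$.
\end{lem}

\begin{proof}
We may take $\eta=1$. For $k\ge1$, testing with $w_k=\max\{-k,\min\{w,k\}\}$ gives $\|\nabla w_k\|_2^2\le3k$. By \eqref{sob}, $\m(\{|w|>k\})\le Ck^{-\kappa}$. Hence
\[
\m(\{|\nabla w|>t\})\le3kt^{-2}+Ck^{-\kappa}.
\]
For $t\ge1$ and $k=t^{2/(1+\kappa)}$, the right side is $Ct^{-2\kappa/(1+\kappa)}$. Both distribution functions are integrable because $\kappa>1$.
\end{proof}

The second lemma is a form of the div-curl estimate of \cite{CLMS}; see \cite{HS} for a subelliptic version. Set
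\[
[f]_{x,R}:=\sup\Big\{s\fint_{B_s(y)}|\nabla f|:\ d(x,y)+s\le R\Big\}.
\]

\begin{lem}\label{divcurl}
Let $V$ be divergence free. Let $a\in W^{1,2}_0(2B)$ and $f\in W^{1,2}_{\rm loc}(100B)$ be bounded. Then
\[
\Big|\int a\ip V{\nabla f}\Big|\le C\|V\|_2\|\nabla a\|_2\,[f]_{x,100}.
\]
\end{lem}

\begin{proof}
By approximation, assume that $a$ is Lipschitz with compact support in $2B$. The integral then equals $-\int f\ip V{\nabla a}$. Write $[f]=[f]_{x,100}$. By \eqref{poin} and the John--Nirenberg inequality,
\begin{equation}\label{JN}
\Big(\fint_{B'}|f-f_{B'}|^4\Big)^{1/4}\le C[f]
\end{equation}
for all balls $B'$ with center in $3B$ and radius at most $3$.

Let $M$ be the uncentered maximal operator over balls of radius at most $20$. Put
\[
g=M|\nabla a|,\qquad t_k=2^kC_0\|\nabla a\|_2,\qquad O_k=\{g>t_k\}\quad(k\ge0).
\]
Choose $C_0$ large. By doubling and the maximal inequality, $O_0$ is contained in $3B$ and contains no ball of radius $1/4$. By \eqref{poin}, the restriction of $a$ to $X\setminus O_k$ is $Ct_k$-Lipschitz. Let $a_k$ be an extension of this restriction with the same Lipschitz constant. For large $k$ we have $O_k=\emptyset$, so $a=a_0+\sum_k(a_{k+1}-a_k)$ is a finite sum.

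The function $a_0$ vanishes outside $3B$. Therefore
\[
\Big|\int f\ip V{\nabla a_0}\Big|=\Big|\int(f-f_{3B})\ip V{\nabla a_0}\Big|\le Ct_0\|V\|_2[f].
\]
Next, take a Whitney covering $\{B_{k,i}\}_i$ of $O_k$ with bounded overlap, and a subordinate Lipschitz partition of unity $\{\phi_{k,i}\}_i$. Since $|a_{k+1}-a_k|\le Ct_k\dist(\cdot,X\setminus O_k)$, the functions $b_{k,i}=\phi_{k,i}(a_{k+1}-a_k)$ satisfy $|\nabla b_{k,i}|\le Ct_k$. We may subtract $f_{B_{k,i}}$ from $f$ because $V$ is divergence free. With $G=(M|V|^{4/3})^{3/4}$, H\"older's inequality and \eqref{JN} then give
\[
\Big|\int f\ip V{\nabla b_{k,i}}\Big|\le Ct_k[f]\int_{B_{k,i}}G .
\]
Since $\sum_kt_k1_{O_k}\le2g$, the sum over $i$ and $k$ is at most
\[
C[f]\int gG\le C[f]\,\|\nabla a\|_2\|V\|_2 . \qedhere
\]
\end{proof}

\section{From small energy to Lipschitz continuity}

We begin with the gauge, constructed as in \cite{Sc}.

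\begin{lem}\label{gauge}
Let $\A$ be an antisymmetric matrix of $L^2$ vector fields on a ball $B$. There is $Q\in W^{1,2}(B,SO(\ell))$ such that the entries of $\omega:=Q^T\nabla Q+Q^T\A Q$, extended by zero, are divergence free. Moreover, $\|\omega\|_2+\|\nabla Q\|_2\le3\|\A\|_2$.
\end{lem}

\begin{proof}
Minimize $\int_B|\nabla Q+\A Q|^2=\int_B|\omega|^2$ over $W^{1,2}(B,SO(\ell))$, with no boundary condition. A minimizing sequence subconverges weakly and almost everywhere, so a minimizer exists. Comparison with $Q=I$ gives the estimate.

The matrix $\omega$ is antisymmetric. For a Lipschitz antisymmetric matrix function $\xi$ on $X$, the variation $Qe^{t\xi}$ gives
\[
0=\int_B\ip\omega{\nabla\xi+\omega\xi-\xi\omega}=\int_B\ip\omega{\nabla\xi}. \qedhere
\]
\end{proof}

\begin{prop}\label{decay}
Let $u$ be weakly harmonic on $B_{100R}(y)$, where $100R\le1$, and suppose that $\theta(y,2R)\le\epsilon^2\le1$. Then for $0<\tau\le1/2$,
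\[
\tau R\fint_{B_{\tau R}(y)}|\nabla u|\le(C\tau+C_\tau\epsilon)\,[u]_{y,100R}.
\]
\end{prop}

\begin{proof}
Normalize $B=B_R(y)$ and write $[u]=[u]_{y,100}$. Apply Lemma \ref{gauge} on $2B$, so that $\|\omega\|_2+\|\nabla Q\|_2\le C\epsilon$. Put $W=Q^T\nabla u$. Then $|W|=|\nabla u|$.

Let $f$ minimize $\int_B|W-\nabla f|^2$ over $W^{1,2}(B,\R^\ell)$. It exists by \eqref{poin}. The field $V=1_B(W-\nabla f)$ is orthogonal on $B$ to all gradients, so its components are divergence free. Let $\chi$ be a Lipschitz cutoff function, supported in $2B$ and equal to $1$ on $B$. Then
\[
\|V\|_2^2=\int_B\ip VW=\sum_{i,j}\int\chi\big(Q_{ji}-(Q_{ji})_{2B}\big)\ip{V^i}{\nabla u^j}.
\]
Lemma \ref{divcurl} and \eqref{poin} give $\|V\|_2\le C\epsilon[u]$.

Let $h$ be the harmonic replacement of $f$ on $B$, and let $\phi\in W^{1,2}_0(B,\R^\ell)$ be bounded. Test \eqref{eq} with $Q\phi$. Since $Q^T\A-\nabla Q^T=\omega Q^T$, we obtain
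\[
\int\ip{\nabla(f-h)}{\nabla\phi}=\int\ip W{\nabla\phi}=\sum_{i,j,k}\int\phi^iQ_{kj}\ip{\omega_{ij}}{\nabla u^k}.
\]
By Lemma \ref{divcurl}, the right side is at most $C\epsilon[u](\|\nabla\phi\|_2+\|\phi\|_\infty)$ in absolute value. Lemma \ref{trunc} now gives $\|\nabla(f-h)\|_1\le C\epsilon[u]$.

It follows that $\|W-\nabla h\|_{L^1(B)}\le C\epsilon[u]$, and so $\|\nabla h\|_{L^1(B)}\le C[u]$. By \eqref{grad} and doubling,
\[
\fint_{\tau B}|\nabla u|\le\sup_{\frac12B}|\nabla h|+\fint_{\tau B}|W-\nabla h|\le(C+C_\tau\epsilon)[u].
\]
Multiplying by $\tau$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
(1) Choose first $\tau$ and then $\epsilon$ so that $C\tau+C_\tau\epsilon\le1/2$ in Proposition \ref{decay}. Suppose that $d(p,x)+\rho\le r$. If $d(x,y)+s\le\tau\rho/100$, the proposition applies at $y$ with $R=s/\tau$, and $d(x,y)+100R\le\rho$. Hence
\[
[u]_{x,\tau\rho/100}\le\tfrac12[u]_{x,\rho}.
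\]
Since $[u]_{p,r}\le\epsilon$, iteration gives $\alpha>0$ such that $[u]_{x,\rho}\le C(\rho/r)^\alpha$ for $x\in B_{3r/4}(p)$ and $\rho\le r/4$. By \eqref{poin} and the usual telescoping of means, $u$ is H\"older continuous. More precisely, for $x\in B_{r/2}(p)$ and $B_j:=B_{2^{-j}r/16}(x)$,
\[
\osc_{B_j}u\le C2^{-j\alpha}.
\]

Let $h_j$ be the harmonic replacement of $u$ on $B_j$, and put
\[
a_j^2=\fint_{B_j}|\nabla u|^2,\qquad e_j^2=\fint_{B_j}|\nabla(u-h_j)|^2 .
\]
The maximum principle gives $|u-h_j|\le C2^{-j\alpha}$. Testing \eqref{eq} with $u-h_j$, we find $e_j\le C2^{-j\alpha/2}a_j$.

The function $h_{j+1}-h_j$ is the harmonic replacement of $u-h_j$ on $B_{j+1}$. Thus \eqref{grad} gives $\sup_{B_{j+2}}|\nabla(h_{j+1}-h_j)|\le Ce_j$. Likewise $\sup_{B_1}|\nabla h_0|\le Ca_0$. Summing these bounds,
\[
a_{j+1}\le\sup_{B_{j+1}}|\nabla h_j|+Ce_j\le Ca_0+C\sum_{i=0}^j2^{-i\alpha/2}a_i .
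\]
The discrete Gronwall inequality yields $a_j\le Ca_0\le C\theta(p,r)^{1/2}/r$ for all $j$.

By \eqref{poin}, this gives the asserted Lipschitz bound for points of $B_{r/2}(p)$ at distance at most $r/32$. Points farther apart can be joined through $p$ by a path in $B_{r/2}(p)$ of length less than $r$.

(2) Let $\delta=\osc_{B_r(p)}u$, and let $c$ be the mean of $u$ on $B_r(p)$. Test \eqref{eq} with $\chi^2(u-c)$, where $\chi$ is a cutoff function. If $\delta$ is small, the right side can be absorbed. We obtain $\theta(y,s)\le C\delta^2$ whenever $d(p,y)+2s\le r$.

After decreasing $\epsilon$, part (1) applies on $B_{r/4}(x)$ for each $x\in B_{r/2}(p)$. This proves the bound for points at distance less than $r/8$. For other pairs it is immediate.

(3) Fix $p\in\Omega$. By H\"older's inequality and Bishop--Gromov,
\[
\theta(y,s)^{1/2}\le C\,\m(B_1(p))^{-1/n}\|\nabla u\|_{L^n(B_r(p))}\qquad\text{if }d(p,y)+s\le r .
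\]
Hence part (1) applies for small $r$.
\end{proof}

\section{Energy minimizing maps}

From now on $N$ is simply connected. We use the following result of Hardt--Lin \cite[Lemma 6.1]{HL}, in the form given in \cite[Section 2]{BPV}. Let $D\subset\R^\ell$ be a large cube containing $N$. There is a closed set $Y\subset D\setminus N$, contained in finitely many affine planes of codimension three, and a locally Lipschitz retraction $P:D\setminus Y\to N$ with $|\nabla P|\le C/\dist(\cdot,Y)$.

Fix $\sigma>0$ so small that the closed $5\sigma$-neighborhood of $N$ is tubular and misses $Y$. The next two lemmas adapt the arguments of \cite{HKL}.

\begin{lem}\label{proj}
Let $U\subset X$ be bounded and open, let $w\in W^{1,2}(U,\conv N)$, and put $F=\{\dist(w,N)\ge\sigma\}$. There is $\widetilde w\in W^{1,2}(U,N)$ such that $\widetilde w=\pi\circ w$ outside $F$ and
\[
\int_F|\nabla\widetilde w|^2\le C\int_F|\nabla w|^2 .
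\]
Outside $F$ we have $|\nabla\widetilde w|\le(1+C\dist(w,N))|\nabla w|$.
\end{lem}

\begin{proof}
Let $\xi:\R^\ell\to[0,1]$ be Lipschitz, with $\xi=0$ where $\dist(\cdot,N)\le\sigma$ and $\xi=1$ where $\dist(\cdot,N)\ge2\sigma$. For $|a|<\sigma$, define
\[
R_a(y)=\begin{cases}P\big(\pi(y)+\xi(y)(y-a-\pi(y))\big),&\dist(y,N)\le2\sigma,\\ P(y-a),&\dist(y,N)\ge2\sigma .\end{cases}
\]
Then $R_a=\pi$ where $\dist(\cdot,N)\le\sigma$. The local Lipschitz constant of $R_a$ at $y\in\conv N$ is at most $L_a(y):=C(1+\dist(y-a,Y)^{-1})$.

Since $Y$ has codimension three, $\int_{|a|<\sigma}L_a(y)^2\,{\rm d}a\le C$ uniformly in $y$. By Fubini's theorem, we can choose $a$ such that $w-a\notin Y$ almost everywhere and
\[
\int_FL_a(w)^2|\nabla w|^2\le C\int_F|\nabla w|^2 .
\]
Set $\widetilde w=R_a\circ w$. To see that this is a Sobolev map, multiply $R_a$ by a cutoff function that vanishes within distance $1/k$ of $Y+a$ and equals $1$ beyond distance $2/k$. The resulting maps are Lipschitz on $\conv N$, with local constants at most $CL_a$. Their compositions with $w$ are bounded in $W^{1,2}$ and converge to $\widetilde w$ almost everywhere. The estimates follow from locality and the chain rule.
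\end{proof}

\begin{lem}\label{cacc}
If $u$ is energy minimizing on $B_{2r}(x)$ and $r\le1$, then
\[
\theta(x,r)\le C\fint_{B_{2r}(x)}|u-u_{B_{2r}(x)}|^2\le C .
\]
\end{lem}

\begin{proof}
Let $c=u_{B_{2r}(x)}$ and $r\le s<t\le3r/2$. Put $w=c+\chi(u-c)$, where $\chi=0$ on $B_s(x)$, $\chi=1$ outside $B_t(x)$, $0\le\chi\le1$ and $|\nabla\chi|\le1/(t-s)$. The map $\widetilde w$ of Lemma \ref{proj} equals $u$ outside $B_t(x)$. By minimality,
\[
\int_{B_s}|\nabla u|^2\le C\int_{B_t\setminus B_s}|\nabla u|^2+\frac C{(t-s)^2}\int_{B_{2r}}|u-c|^2 .
\]
Add $C\int_{B_s}|\nabla u|^2$ to both sides and divide by $C+1$. The coefficient of $\int_{B_t}|\nabla u|^2$ is now less than $1$, and the standard iteration over radii gives the result.
\end{proof}

\begin{prop}\label{epsreg}
There is $\epsilon_0>0$ such that, if $u$ is energy minimizing on $B_r(x)$, $r\le1/2$ and $\theta(x,r)\le\epsilon_0$, then $r_u(x)\ge r/4$.
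\end{prop}

\begin{proof}
Normalize a ball $B=B_\rho(y)\subset B_r(x)$ with $\rho\le r/2$, and write $\theta=\theta(y,\rho)$. Let $h$ be the harmonic replacement of $u$ on $B$. By \eqref{eq} and Lemma \ref{trunc}, $\|u-h\|_1\le C\theta$. By \eqref{sob}, $\|u-h\|_{2\kappa}\le C\theta^{1/2}$. Interpolation gives $\|u-h\|_2^2\le C\theta^{1+b}$ for some $b=b(\kappa)>0$.

For $\tau\le1/4$, Lemma \ref{cacc}, \eqref{poin} and \eqref{grad} give
\[
\theta(y,\tau\rho)\le C\tau^2\theta+C_\tau\theta^{1+b}.
\]
For a suitable fixed $\tau$, the right side is at most $\theta$ as soon as $\theta$ is small. Iterating from $\rho=r/2$, we obtain $\theta(y,s)\le C\epsilon_0$ for all $y\in B_{r/2}(x)$ and $s\le r/2$. Now apply Theorem \ref{A}(1) on $B_{r/2}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(1)]
Lemma \ref{cacc} and \eqref{poin} give a reverse H\"older inequality for $|\nabla u|$. By Gehring's lemma and Lemma \ref{cacc}, there is $q>2$ such that
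$\int_{B_{3/2}(p)}|\nabla u|^q\le C\m(B_1(p))$.

It suffices to consider $s\le1/8$. If $y\in B_1(p)$ and $r_u(y)<s$, then Proposition \ref{epsreg} gives $\fint_{B_{4s}(y)}|\nabla u|^q\ge cs^{-q}$. Vitali's covering lemma concludes the proof.
\end{proof}

\begin{prop}\label{compact}
Let $(X_i,d_i,\m_i,x_i)\to(X,d,\m,x)$ be a convergent sequence of $\RCD(K,n)$ spaces. Let $u_i:B_{R_i}(x_i)\to N$ be energy minimizing, with $R_i\to\infty$. Then a subsequence converges in $L^2_{\rm loc}$ to an energy minimizing map $u:X\to N$, and $|\nabla u_i|^2\m_i\rightharpoonup|\nabla u|^2\m$.
\end{prop}

\begin{proof}
By Lemma \ref{cacc} and fact (a) of Sect.~\ref{conv}, we may assume that $u_i\to u\in W^{1,2}_{\rm loc}(X,N)$ in $L^2_{\rm loc}$, and that $|\nabla u_i|^2\m_i\rightharpoonup\nu\ge|\nabla u|^2\m$.

Let $v\in W^{1,2}_{\rm loc}(X,N)$ agree with $u$ outside $B_\rho(x)$, where $\nu(\partial B_\rho(x))=0$. Apply fact (b) to a cutoff of $v$, and compose with the $1$-Lipschitz projection onto $\conv N$. This gives maps $v_i$, with values in $\conv N$, that converge to $v$ in $L^2$ on $B_{\rho+2}(x_i)$. On these balls their energy densities are dominated by equi-integrable functions converging to $|\nabla v|^2$. Since $\dist(v_i,N)\to0$ in $L^2$, equi-integrability gives
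\begin{equation}\label{ei}
\int_{B_\rho(x_i)}\dist(v_i,N)|\nabla v_i|^2\longrightarrow0 .
\end{equation}

For $0<\delta<1$, put
\[
\chi_i=\min\{1,(d_i(x_i,\cdot)-\rho)^+/\delta\},\qquad w_i=(1-\chi_i)v_i+\chi_iu_i .
\]
Let $\widetilde w_i$ be given by Lemma \ref{proj}, and let $A_i=B_{\rho+\delta}(x_i)\setminus B_\rho(x_i)$. Comparing $u_i$ with $\widetilde w_i$, we obtain
\begin{align*}
\int_{B_\rho(x_i)}|\nabla u_i|^2\le{}&\int_{B_\rho(x_i)}\big(1+C\dist(v_i,N)\big)|\nabla v_i|^2\\
&+C\int_{A_i}\big(|\nabla u_i|^2+|\nabla v_i|^2+\delta^{-2}|u_i-v_i|^2\big).
\end{align*}
The integral of $|u_i-v_i|^2$ over $A_i$ tends to zero, because $u=v$ outside $B_\rho(x)$. Let $i\to\infty$, using \eqref{ei}, and then let $\delta\to0$. We find
\[
\int_{B_\rho(x)}|\nabla u|^2\le\nu(B_\rho(x))\le\int_{B_\rho(x)}|\nabla v|^2 .
\]
Thus $u$ is minimizing. Taking $v=u$ shows that $\nu=|\nabla u|^2\m$.
\end{proof}

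\section{From cones to the size of the singular set}

In the last two sections we work under the hypotheses of Theorem \ref{B}(2), and constants may also depend on $v_0$. Put
\[
\vartheta(y,r):=r^{2-n}\int_{B_r(y)}|\nabla u|^2 .
\]
For $y\in B_{3/2}(p)$ and $r\le1/4$, the volume of $B_r(y)$ is comparable to $r^n$. By Lemma \ref{cacc} and Proposition \ref{epsreg}, there are $\Lambda,\epsilon_1>0$ such that, for these $y$ and $r$,
\begin{equation}\label{bounds}
\vartheta(y,r)\le\Lambda,\qquad\text{and}\qquad \vartheta(y,r)\ge\epsilon_1\ \text{ if }\ r_u(y)<r/4 .
\end{equation}

\begin{lem}\label{mono}
Let $u$ be energy minimizing on a noncollapsed $\RCD(0,n)$ cone with vertex $y$. Then for $0<s<t$,
\[
\vartheta(y,t)-\vartheta(y,s)=2\int_{B_t(y)\setminus B_s(y)}r^{2-n}|\partial_ru|^2 .
\]
In particular, if $\vartheta(y,\cdot)$ is constant, then $u$ is invariant under the dilations about $y$.
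\end{lem}

\begin{proof}
Let $\xi$ be a smooth function on $[0,\infty)$ with compact support that is constant near $0$. For small $\tau$, the map $\Phi_\tau(r,z)=(r+\tau r\xi(r),z)$ is bi-Lipschitz. Compute the energy of $u\circ\Phi_\tau^{-1}$ by \eqref{warp} and differentiate at $\tau=0$. This gives
\[
\int\big((n-2)\xi+r\xi'\big)|\nabla u|^2=2\int r\xi'|\partial_ru|^2 .
\]
As in the Euclidean case, we let $\xi$ approach the indicator function of $[0,\rho]$ and integrate in $\rho$.
\end{proof}

\begin{defn}
Let $y\in B_1(p)$ and $0<\zeta\le1/8$. A scale $r$ is \emph{$\zeta$-conical} at $y$ if
\[
r\le\zeta^2\qquad\text{and}\qquad\mathsf V(y,\zeta r)-\mathsf V(y,r/\zeta)\le\zeta .
\]
It is \emph{$\zeta$-good} at $y$ if, in addition, $\osc_{[\zeta r,\,r/\zeta]}\vartheta(y,\cdot)\le\zeta$.
\end{defn}

Since $\mathsf V(y,\cdot)$ is monotone and bounded, for each $\gamma\in(0,1/2]$ we have
\begin{equation}\label{fewbad}
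\#\{i\ge0:\ \gamma^i\text{ is not $\zeta$-conical at }y\}\le C(\gamma,\zeta).
\end{equation}

We will repeatedly use the following \emph{blow-up}. Consider a sequence of spaces and maps as in Theorem \ref{B}(2), and scales $r_i$ that are $\zeta_i$-conical at points $y_i$, with $\zeta_i\to0$. Rescale by $r_i^{-1}$. By Sect.~\ref{conv} and Proposition \ref{compact}, a subsequence converges to a minimizer on a noncollapsed $\RCD(0,n)$ cone with vertex $y=\lim y_i$. The quantities $\mathsf V$ and $\vartheta$ converge whenever the centers converge and the rescaled radii have a positive finite limit. If $r_i$ is $\zeta_i$-good at $y_i$, then $\vartheta(y,\cdot)$ is constant in the limit.

\begin{lem}\label{almost}
For each $\beta\in(0,1)$ there is $\zeta>0$ such that, if $r$ is $\zeta$-conical at $y$, then
\[
\vartheta(y,s)\le\vartheta(y,t)+\beta\qquad\text{whenever }\beta r\le s\le t\le r/\beta .
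\]
\end{lem}

\begin{proof}
A blow-up of counterexamples would contradict Lemma \ref{mono}.
\end{proof}

\begin{lem}\label{count}
Let $\gamma\in(0,1/2]$, $\zeta\in(0,1/8]$ and $\delta>0$. For all $y\in B_1(p)$ and $j\ge1$,
\[
\#\{0\le i<j:\ \gamma^i\text{ is not $\zeta$-good at }y\}\le\delta j+C(\gamma,\zeta,\delta).
\]
\end{lem}

\begin{proof}
Choose an integer $L$ with $\gamma^L\le\zeta$, and let $\beta=\min\{\gamma^L,\delta\zeta/2\}$. Let $\zeta'\le\zeta$ be given by Lemma \ref{almost}. For $i\ge L+2$, put
\[
b_i=\vartheta(y,\gamma^{i-L})-\vartheta(y,\gamma^{i+L})+2\beta .
\]
If $\gamma^i$ is $\zeta'$-conical, then $b_i$ bounds the oscillation of $\vartheta(y,\cdot)$ on $[\gamma^{i+L},\gamma^{i-L}]$. Hence $b_i\ge0$, and $b_i>\zeta$ unless $\gamma^i$ is $\zeta$-good. The number of remaining indices is bounded by \eqref{fewbad}, and they satisfy $b_i\ge-\Lambda$. Finally, the sum telescopes:
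\[
\sum_{L+2\le i<j}b_i\le2L\Lambda+2\beta j\le2L\Lambda+\delta\zeta j .
\]
Dividing by $\zeta$ gives the assertion.
\end{proof}

The next lemma is the cone-splitting principle of \cite{CN}, applied to the space and the map together.

\begin{lem}\label{split}
There is $C_0=C_0(n)$ such that for each $\gamma\in(0,1/2]$ there is $\zeta>0$ with the following property. Let $G\subset B_1(p)$ have diameter at most $2r$. Suppose that, for every $y\in G$, the scale $r$ is $\zeta$-good at $y$ and $r_u(y)<\zeta r$. Then $G$ is covered by at most $C_0\gamma^{3-n}$ balls of radius $\gamma r$.
\end{lem}

\begin{proof}
Choose $C_0$ so that, for every $\gamma\le1/2$, a closed ball of radius $2$ in $\R^{n-3}$ is covered by at most $C_0\gamma^{3-n}$ balls of radius $\gamma/2$. Suppose that the assertion fails for some $\gamma$, and blow up a sequence of counterexamples $G_i$ at points $y_i\in G_i$. Denote the limit by $(X,u)$. We may assume that the closures of the $G_i$ converge to a compact set $G$.

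Each $y\in G$ is a vertex of $X$, and $\vartheta(y,\cdot)$ is a constant. By \eqref{bounds}, this constant is at least $\epsilon_1$. By Lemma \ref{mono}, $u$ is invariant under the dilations $\delta^y_\lambda$ about $y$.

Write $X=\R^k\times X'$, where $X'$ contains no line. Let $y\ne y'$ be two vertices. The segment between them extends beyond $y'$ to a ray from $y$, and beyond $y$ to a ray from $y'$. The cone structure at $y$ shows that the union of these rays is a line. Its $X'$-component must be constant. Thus $G\subset\R^k\times\{o\}$ for some $o\in X'$.

Geodesics in a product project to geodesics in the factors. Hence the dilations about the points of $G$ all act in the same way on $X'$, and they act on $\R^k$ as Euclidean dilations. It follows that $\delta^y_\lambda\circ\delta^{y'}_{1/\lambda}$ is the translation by $(\lambda-1)(y'-y)$. So $u$ is invariant under all translations parallel to the affine hull $L$ of $G$.

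Consequently $\vartheta(y,t)\ge\epsilon_1$ for all $y\in L$ and $t>0$. By \eqref{thin}, $\dim L\le n-3$. Therefore $G$ is covered by at most $C_0\gamma^{3-n}$ balls of radius $\gamma/2$. For large $i$, the same number of balls of radius $\gamma$ covers the rescaled $G_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
Fix $\eta\in(0,1)$. By Bishop--Gromov, there is $C_1\ge C_0$, independent of $\gamma$, such that every subset of $B_1(p)$ of diameter at most $2r\le2$ is covered by at most $C_1\gamma^{-n}$ balls of radius $\gamma r$. Choose $\gamma\le1/2$ with $2C_1\le\gamma^{-\eta/2}$, and let $\zeta$ be given by Lemma \ref{split}.

Put $S_j=\{r_u<\zeta\gamma^j\}\cap B_1(p)$. To each $y\in S_j$ associate the set $T$ of indices $0\le i<j$ for which $\gamma^i$ is not $\zeta$-good at $y$. There are at most $2^j$ such sets. By Lemma \ref{count}, each satisfies $\#T\le\eta j/6+C$.

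Fix $T$, and let $S_{j,T}$ be the set of points with this index set. It has diameter at most $2$. We subdivide it in $j$ steps. At step $i$, each piece of diameter at most $2\gamma^i$ is divided into pieces of diameter at most $2\gamma^{i+1}$. If $i\notin T$, then $C_1\gamma^{3-n}$ pieces suffice by Lemma \ref{split}. If $i\in T$, then $C_1\gamma^{-n}$ pieces suffice.

In the end there are at most $(C_1\gamma^{3-n})^j\gamma^{-3\#T}$ pieces, each of measure at most $C\gamma^{nj}$. Summing over $T$,
\[
\Ha^n(S_j)\le C\big(2C_1\gamma^{3-\eta/2}\big)^j\le C\gamma^{j(3-\eta)} .
\]
Since $\eta$ is arbitrary, this proves the volume estimate for every $q<3$.

The $L^q$ bound follows from $|\nabla u|\le1/r_u$ and the volume estimate with a larger exponent. The $s$-neighborhood of $\mathrm{Sing}(u)$ lies in $\{r_u<s\}$, which gives the bound on the Minkowski dimension.
\end{proof}

\section{The endpoint in dimension three}

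Let $n=3$. Our aim is to remove the term $\delta j$ from Lemma \ref{count}. Let $\mathcal E_0$ be the set of energies $\int_{S^2}|\nabla\varphi|^2$ of smooth harmonic maps $\varphi:S^2\to N$, and put $\mathcal E=\mathcal E_0\cup\frac12\mathcal E_0$.

\begin{lem}\label{sard}
The set $\mathcal E$ has Lebesgue measure zero.
\end{lem}

\begin{proof}
We use the usual finite-dimensional reduction; see \cite[Chapter 3]{Si}. Near a smooth harmonic map $\varphi$, parametrize $C^{2,\alpha}(S^2,N)$ by $\xi\mapsto\pi(\varphi+\xi)$, where $\xi$ is a section of $\varphi^*TN$. The Euler--Lagrange operator is a smooth map from $C^{2,\alpha}$ sections to $C^{0,\alpha}$ sections, and its derivative at $0$ is Fredholm.

Project the equation onto the range of this derivative. The implicit function theorem then shows that all harmonic maps near $\varphi$ lie on a finite-dimensional $C^\infty$ submanifold. They are critical points of the restriction of the energy to this submanifold. By Sard's theorem, their energies form a null set.

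The smooth harmonic maps form a separable subset of $C^{2,\alpha}$. Hence countably many such neighborhoods cover them.
\end{proof}

\begin{lem}\label{link}
Let $Z$ be a noncollapsed $\RCD(1,2)$ space, and let $\varphi:Z\to N$ be weakly harmonic. Then $\int_Z|\nabla\varphi|^2\in\mathcal E$.
\end{lem}

\begin{proof}
By Lytchak--Stadler \cite{LS}, $Z$ is an Alexandrov surface of curvature at least $1$. It is therefore a sphere, a projective plane or a disc. In the last two cases, pass to the double cover or to the double, which is an Alexandrov sphere. The lift of $\varphi$ has twice the energy. It is weakly harmonic, because test functions can be averaged under the involution, and the test functions on $Z$ are unrestricted at the boundary.

It remains to treat an Alexandrov sphere. Such a surface is the image of the round $S^2$ under a homeomorphism that preserves the conformal modulus of curve families. This goes back to Reshetnyak; see \cite[Theorems 1.3 and 1.5]{Ik}. By \cite{Wi}, composition with this homeomorphism identifies the bounded Sobolev functions on the two surfaces and preserves their Dirichlet integrals. We thus obtain a weakly harmonic map on $S^2$ with the same energy. It is smooth by H\'elein's theorem \cite{He}.
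\end{proof}

\begin{lem}\label{barrier}
For each $a\in\R\setminus\mathcal E$ there is $\zeta>0$ such that, if $r$ is $\zeta$-conical at $y$ and $\vartheta(y,r)\le a$, then $\vartheta(y,r/2)\le a$.
\end{lem}

\begin{proof}
Otherwise a blow-up gives a minimizer $u$ on a cone over some $Z$, with
\[
\vartheta(y,1)\le a\le\vartheta(y,1/2).
\]
By Lemma \ref{mono}, $\vartheta(y,\cdot)=a$ on $[1/2,1]$, and $u(r,z)=\varphi(z)$ for $1/2<r<1$. Test functions of the form $\xi(r)\psi(z)$ show that $\varphi$ is weakly harmonic on $Z$.

The energy of $u$ on the annulus $1/2<r<1$ equals $a/2$. By \eqref{warp}, it also equals $\frac12\int_Z|\nabla\varphi|^2$. Lemma \ref{link} gives $a\in\mathcal E$, a contradiction.
\end{proof}

\begin{prop}\label{finite}
For each $\zeta\in(0,1/8]$ and $y\in B_1(p)$, at most $C(\zeta)$ of the scales $2^{-j}$, $j\ge0$, fail to be $\zeta$-good at $y$.
\end{prop}

\begin{proof}
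By Lemma \ref{sard}, we can choose levels $a_0<\dots<a_m$ outside $\mathcal E$, with $a_0<0$, $a_m>\Lambda$ and $a_k-a_{k-1}\le\zeta/2$. Choose an integer $L$ with $2^{-L}\le\zeta/4$. Let $\zeta'\le\zeta$ be so small that Lemma \ref{almost} holds with $\beta=2^{-L}$, and Lemma \ref{barrier} holds for every $a_k$. These choices are independent of $X$, $u$ and $y$.

For $j\ge2$, define $I(j)\in\{1,\dots,m\}$ by
\[
a_{I(j)-1}<\vartheta(y,2^{-j})\le a_{I(j)} .
\]
If $2^{-j}$ is $\zeta'$-conical, then $I(j+1)\le I(j)$. By \eqref{fewbad}, the sequence $I$ increases at most $C$ times. It therefore changes at most $m(C+1)$ times.

Hence, for all but $C(\zeta)$ values of $j$, the scale $2^{-j}$ is $\zeta'$-conical and $I(j-L)=I(j+L)$. For these $j$, Lemma \ref{almost} bounds the oscillation of $\vartheta(y,\cdot)$ on $[2^{-j-L},2^{-j+L}]$ by $\zeta/2+2\beta\le\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
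We first claim that there is $\zeta>0$ such that, if $r$ is $\zeta$-good at $y$, then
\begin{equation}\label{annulus}
r_u(z)\ge\zeta r\qquad\text{whenever }r/2\le d(y,z)<r .
\end{equation}
Otherwise a blow-up gives a dilation invariant minimizer on a cone, together with a point $z$ different from the vertex. By \eqref{bounds}, $\vartheta(z,t)\ge\epsilon_1$ for all $t>0$. By dilation invariance, the same inequality holds along the open ray through $z$. This contradicts \eqref{thin}, and proves the claim.

Let $S$ be a maximal subset of $\{r_u<s\}\cap B_1(p)$ whose points are at mutual distance at least $s$. It suffices to bound $\#S$.

Fix $y\in S$, and suppose that the annulus $B_{2^{-j}}(y)\setminus B_{2^{-j-1}}(y)$ meets $S$. Then $j\ge-1$ and $2^{-j}>s$. By \eqref{annulus}, either $2^{-j}$ is not $\zeta$-good at $y$, or $2^{-j}<s/\zeta$. Proposition \ref{finite} now shows that at most $M$ dyadic annuli about $y$ meet $S$, where $M=M(K,N,v_0)$ is an integer.

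We show by induction on $M$ that every finite set $S\subset B_1(p)$ with this property has at most $C_2^M$ points, where $C_2$ depends only on the doubling constant. If $M=0$, then $S$ has at most one point. In general, suppose that $D=\diam S>0$, and divide $S$ into at most $C_2$ pieces of diameter at most $D/4$.

Each $y\in S$ has distance at least $D/2$ from some point of $S$. That point lies in a dyadic annulus about $y$ of inner radius greater than $D/4$, and this annulus misses the piece containing $y$. So each piece has the property with $M-1$ in place of $M$. This completes the induction and proves the covering statement.

Letting $s\to0$ bounds the number of singular points. Finally, $\{|\nabla u|>t\}\subset\{r_u<1/t\}$ up to a null set, and a ball of radius $s\le1$ has volume at most $Cs^3$. This gives the weak $L^3$ bound.
\end{proof}

\end{document}
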